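# Binary rank can be quasi-polynomially larger than nonnegative rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** A 0/1 matrix of nonnegative rank $r$ has binary rank at most $r^{O(\log r)}$. Watson (2016) asked how large the gap can be, and gave examples with ratio $4/3$. We construct total 0/1 matrices with nonnegative rank at most $r$ and binary rank $r^{\Omega(\log r/(\log\log r)^5)}$. So the largest gap between the logarithms of the two ranks is quadratic, up to lower-order factors. The lower bound also holds amortized over Kronecker powers. We obtain it from a nearly optimal separation between nonnegative degree and unambiguous certificate complexity.

## 1. Introduction

For a nonnegative integer matrix $B$, the *nonnegative rank* $\operatorname{rank}_+(B)$ is the least $r$ such that $B=\sum_{i=1}^r u_iv_i^{\top}$ with nonnegative real vectors $u_i,v_i$. Requiring nonnegative integer vectors gives the *nonnegative integer rank* $\operatorname{rank}_{\mathbb N}(B)$.

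For a 0/1 matrix $M$, the latter is the *binary rank* $\operatorname{br}(M)$: the least number of all-ones rectangles that partition the ones of $M$. It is also the biclique partition number of the associated bipartite graph, and its logarithm is the unambiguous communication complexity of $M$. See [Par] for a survey. Logarithms are to base 2.

### Previous results

A theorem of Lovász and Saks [LS] implies that every 0/1 matrix with $\operatorname{rank}_+(M)\le r$, where $r\geq2$, satisfies
$$\operatorname{br}(M)\le r^{O(\log r)}. \tag{1}$$

Watson [Wat] showed that the two ranks can differ. He found a matrix $W$ with ranks 4 and 5, and a family with $\operatorname{br}=\frac43\operatorname{rank}_+$. He also proved an exponential gap for *partial* matrices, to which (1) does not apply. He asked:

> What is the best separation between log of nonnegative rank and log of binary rank for total 0-1 matrices? We know it is at least an additive constant and at most quadratic.

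I know of no previous super-constant separation of the logarithms. Watson proposed to obtain one from Kronecker powers and conjectured that $\operatorname{br}(W^{\otimes s})=5^s$. As reported in [Kro], Shitov and Poindexter have since shown that binary rank is not multiplicative, and Obuchi disproved the conjecture.

The quasi-polynomial gaps between real rank and binary rank in [BBGJK, Pab] do not answer the question. They bound the rectangle cover number from below, so they apply equally to nonnegative rank. For matrices with large entries, Gouveia and Wiebe [GW] showed that $\operatorname{rank}_{\mathbb N}$ is unbounded even when $\operatorname{rank}_+=2$.

### New results

We show that the quadratic end of Watson's range is the right one.

**Theorem 1.** *There is a constant $c>0$ such that, for every sufficiently large $r$, some square 0/1 matrix $M$ satisfies*
$$\operatorname{rank}_+(M)\le r\qquad\text{and}\qquad \operatorname{br}(M)\ge \Lambda:=r^{\,c\log r/(\log\log r)^5}.$$
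*More precisely, there are a prime $p$ and an integer $e\ge1$ such that:*

1. *$\operatorname{rank}_{\mathbb N}(p^eM)\le r$, and the complement of $M$ has binary rank at most $r$;*
2. *$\operatorname{rank}_{\mathbb N}(\tau M^{\otimes s})\ge\Lambda^s$ for all positive integers $s,\tau$ with $p\nmid\tau$.*

This matches (1) up to the factor $(\log\log r)^5$ in the exponent. By part 2, the same lower bound holds for the asymptotic binary rank $\lim_s\operatorname{br}(M^{\otimes s})^{1/s}$.

We first prove the analogous statement for Boolean functions. A *conjunction* is a product of literals on distinct variables, and its *width* is the number of literals. The *nonnegative degree* $\deg^+(f)$ is the least $w$ such that $f$ is a nonnegative real combination of conjunctions of width at most $w$. Requiring nonnegative integer coefficients gives the *unambiguous certificate complexity* $\mathrm{UC}_1(f)$.

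**Theorem 2.** *For every sufficiently large power of two $n$, there is a total Boolean function $f$ with*
$$\deg^+(f)=O(n\log^2n)\qquad\text{and}\qquad \mathrm{UC}_1(f)\ge n^2.$$

This is also nearly optimal, because $\mathrm{UC}_1(f)\le\deg^+(f)^2$ always holds. Indeed, a conjunction that implies a nonconstant $f$ meets every monomial of top degree in $f$. Querying its variables lowers the degree, and repeating gives a decision tree of depth at most $\deg^+(f)^2$.

### The idea

Gouveia and Wiebe [GW] treat nonnegative integer factorization as a question about affine semigroups, which carry a lattice as well as a cone. Real factorizations see only the cone. We use none of their theorems, but our proof can be phrased in terms of this distinction.

Let $\Gamma_w$ be the affine semigroup generated by the conjunctions of width at most $w$ that imply $f$. Then $\mathrm{UC}_1(f)\le w$ means $f\in\Gamma_w$, whereas $\deg^+(f)\le w$ means that $f$ lies in the cone of $\Gamma_w$. Our function lies in the cone for $w=O(n\log^2n)$, but outside the *lattice* generated by $\Gamma_w$ for every $w<n^2$. The obstruction is a linear functional modulo a prime $p$. The fractional representation escapes it because its denominators are powers of $p$.

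Several tools are borrowed.

- The function uses pointers in the style of [GPW] and cheat sheets in the style of [ABK].
- The counting in Lemma 3 is a Nullstellensatz design for a pigeonhole principle; compare [BR].
- Section 4 combines Razborov's rank measure [Raz], the degree-gap method of [PR], and the decomposition of rectangles into spread pieces [GLMWZ, GGKS, LMMPZ]. Its use of Janson's inequality follows the robust sunflower method [Ros].

## 2. Ingredients

Let $\mathcal J(w)$ be the set of nonnegative integer combinations of conjunctions of width at most $w$. We use three facts:

- $\mathcal J(w)$ is closed under sums.
- $\mathcal J(w)\cdot\mathcal J(w')\subseteq\mathcal J(w+w')$.
- $\mathcal J(w)$ contains every Boolean function with a decision tree of depth $w$.

A *1-certificate* of $f$ is a conjunction $C\le f$. A *weighting* is a map $\mu$ from a Boolean cube to a field. For an integer-valued function $g$, put $\langle\mu,g\rangle=\sum_z\mu(z)g(z)$.

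**Definition.** A *$D$-obstruction* for $f$ is a weighting $\mu$ supported on $f^{-1}(1)$ such that $\langle\mu,1\rangle\ne0$, and $\langle\mu,C\rangle=0$ for every 1-certificate $C$ of width less than $D$.

Since $\langle\mu,f\rangle=\langle\mu,1\rangle\neq0$, a $D$-obstruction shows that $f$ is not an integer combination of such certificates. In particular, $\mathrm{UC}_1(f)\ge D$.

Fix a large $n=2^\ell$ and a prime $p$ with $n<p<2n$. The numbers $k\in\{1,2,4,\dots,n\}$ are called *scales*.

### 2.1 A pigeonhole gadget

There are $2p-1$ *pigeons* and $p-1$ *holes*, together called *nodes*. For a scale $k$, a *$k$-gadget* is a bit string with the following fields:

- for each pigeon, a pointer to a hole and a *label* in $[k]$;
- for each hole, a pointer to a pigeon.

Each field has $O(\ell)$ bits and is decoded by a fixed surjection onto its set of values. Thus every string of the right length, which is $O(n\ell)$, is a gadget.

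A pigeon and a hole are *matched* if they point to each other. The matched pairs form a matching, so at least $p$ pigeons are unmatched. A gadget is *$t$-pure* if every hole is matched and every unmatched pigeon has label $t$.

The next lemma says that the label of a pure gadget can be read cheaply if we may divide by $p$, but is hidden modulo $p$.

**Lemma 3.**

*(a) There are functions $h_0,h_1,\dots,h_k\in\mathcal J(O(\ell))$ on $k$-gadgets with $\sum_{t=0}^k h_t=p^2$. If $h_0>0$, some hole is unmatched. If $h_t>0$ with $t\ge1$, some unmatched pigeon has label $t$.*

*(b) There is an $\mathbb F_p$-weighting $\nu$ of $k$-gadgets with $\langle\nu,1\rangle\neq0$ and the following property. If a conjunction $C$ has width less than $p$ and $\langle\nu,C\rangle\ne0$, then for every $t\in[k]$ some $t$-pure gadget satisfies $C$.*

*Proof.* (a) Put
$$h_0=(\#\text{unmatched holes})^2,$$
$$h_t=(1+\#\text{matched holes})\cdot\#\{\text{unmatched pigeons with label }t\}.$$
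Whether a given node is matched is decided by reading two pointers, so these functions lie in $\mathcal J(O(\ell))$. If $u$ holes are unmatched, then $p-1-u$ holes are matched and $p+u$ pigeons are unmatched. Hence
$$\sum_{t=0}^kh_t=u^2+(p-u)(p+u)=p^2.$$

(b) For an injection $\psi$ from holes to pigeons and $t\in[k]$, define a $t$-pure gadget $g(\psi,t)$ as follows, using one fixed bit pattern for each field value. Hole $b$ and pigeon $\psi(b)$ point to each other, and this pigeon has label 1. Every other pigeon points to the first hole and has label $t$.

Let $\nu$ be the sum over all $\psi$ of the unit masses at $g(\psi,1)$. Then
$$\langle\nu,1\rangle=(p+1)(p+2)\cdots(2p-1)\ne0\quad\text{in }\mathbb F_p.$$
It suffices to show that, for $C$ of width less than $p$, the number of $\psi$ with $C(g(\psi,t))=1$ is independent of $t$ modulo $p$.

Let $S$ be the set of nodes whose fields $C$ mentions, so $|S|\le p-1$. The *trace* of $\psi$ is the set of pairs $\{b,\psi(b)\}$ that meet $S$. The trace and $t$ determine the fields of $g(\psi,t)$ on $S$.

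Consider a trace that has $a$ pairs and leaves $u$ pigeons of $S$ uncovered. Then $a+u\le p-1$. The injections with this trace correspond to the injections of the remaining $p-1-a$ holes into the $2p-1-a-u$ pigeons that are neither in $S$ nor in the trace. Their number is
$$\prod_{v=p+1-u}^{2p-1-a-u}v .$$
If $u\ge1$, this product contains the factor $p$, so the trace contributes zero modulo $p$. If $u=0$, the fields on $S$ do not depend on $t$. Summing over traces proves the claim. ∎

### 2.2 A weighting of nonzero strings

For $b\ge1$, define $\omega:\{0,1\}^b\to\mathbb F_p$ by
$$\omega(v)=\mathbf 1[v=0]-(-1)^{|v|},$$
where $|v|$ is the Hamming weight. It is supported on nonzero strings. If a conjunction $C$ leaves at least one variable free, the signs $(-1)^{|v|}$ cancel on $C$, and so
$$\langle\omega,C\rangle=C(0). \tag{2}$$
In particular, $\langle\omega,1\rangle=1$.

### 2.3 Hash functions and an encoding

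**Lemma 4.** *There are maps $\pi_{i,k}:[n]\to[k]$, one for each $i\in[n]$ and scale $k$, with the following property. For every $K\subseteq[n]$ with $|K|\ge2$, there are $i\in K$ and a scale $k\ge|K|/(16\ell)$ such that $\pi_{i,k}(K\setminus\{i\})=[k]$.*

*Proof.* Choose the maps independently and uniformly at random. Let $s=|K|$. If $s\le16\ell$, then $k=1$ works.

Otherwise take the scale with $s/(16\ell)\le k<s/(8\ell)$, so that $(s-1)/k\ge4\ell$. A given $i\in K$ fails with probability at most $k\exp(-(s-1)/k)\le n^{-3}$. By independence, all $i\in K$ fail with probability at most $n^{-3s}$. The union bound over $K$ is at most $\sum_{s\ge2}n^sn^{-3s}<1$. ∎

**Lemma 5.** *For every $L\ge1$, there is a linear map $E:\mathbb F_2^{8L}\to\mathbb F_2^L$ that remains surjective when any $L$ or fewer input bits are fixed arbitrarily.*

*Proof.* Take a uniformly random $L\times8L$ matrix. By Hoeffding's inequality, a given nontrivial combination of its rows has weight at most $L$ with probability at most $\exp(-9L/4)<2^{-L}$. So for some matrix, every such combination has weight greater than $L$. Its rows remain independent after any $L$ columns are deleted. ∎

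## 3. The Boolean function

### 3.1 Definition

Put $L=n\ell(\ell+1)$. There are $n$ *candidates*. Candidate $j\in[n]$ owns the following variables:

- for each scale $k$, a $k$-gadget $g_{j,k}$;
- for each scale $k$, an *array* $z_{j,k}\in\{0,1\}^n$, divided into $k$ *blocks* of length $n/k$;
- a *sheet* $\sigma_j\in\{0,1\}^{8L}$.

Each candidate owns $\Theta(n\ell^2)$ variables, so there are $N=\Theta(n^2\ell^2)$ in all.

Read $E(\sigma_j)$ as a table with one $\ell$-bit number for each pair $(i,k)$. Reduced modulo $n/k$, this number *names* a position in block $\pi_{i,k}(j)$ of $z_{i,k}$.

Candidate $j$ *wins* if both of the following hold.

**(W1)** For each scale $k$, the gadget $g_{j,k}$ has no unmatched hole, and whenever one of its unmatched pigeons has label $t$, block $t$ of $z_{j,k}$ is all zero.

**(W2)** For each $i\ne j$ and each scale $k$, the position that $\sigma_j$ names in block $\pi_{i,k}(j)$ of $z_{i,k}$ contains a one.

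Define $f=1$ if and only if no candidate wins.

Let $W_j$ be the indicator that $j$ wins. It has a decision tree of depth $O(n\ell^2)$: read the variables of $j$, and then the named positions.

At most one candidate wins. Indeed, if $j$ wins, then at scale 1 condition (W1) gives $z_{j,1}=0$, while (W2) gives $z_{i,1}\neq0$ for all $i\ne j$. Therefore
$$1-f=\sum_jW_j\in\mathcal J(O(n\ell^2)). \tag{3}$$

### 3.2 The function lies in the cone

**Proposition 6.** $p^{2(n-1)}f\in\mathcal J(O(n\ell^2))$.

*Proof.* We eliminate candidates one at a time. For $s=n,n-1,\dots,1$, we construct functions $F_K\in\mathcal J(w_s)$, indexed by the $s$-element sets $K\subseteq[n]$, such that:

- $\sum_{|K|=s}F_K=p^{2(n-s)}$ identically;
- on every input with $F_K>0$, no candidate outside $K$ wins.

Start with $F_{[n]}=1$ and $w_n=0$.

Let $|K|=s\ge2$, and take $i$ and $k$ from Lemma 4. For each $t\in[k]$, choose $j_t\in K\setminus\{i\}$ with $\pi_{i,k}(j_t)=t$. Let $Z_t$ be the indicator that block $t$ of $z_{i,k}$ is all zero. Both $Z_t$ and $1-Z_t$ lie in $\mathcal J(n/k)$, and $n/k\le16n\ell/s$. Lemma 3(a), applied to $g_{i,k}$, gives
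$$p^2=\Big(h_0+\sum_{t=1}^kh_t(1-Z_t)\Big)+\sum_{t=1}^kh_tZ_t. \tag{4}$$
Where the bracketed term is positive, candidate $i$ violates (W1). Where $h_tZ_t$ is positive, candidate $j_t$ violates (W2), whatever its sheet contains.

Multiply (4) by $F_K$. Assign the bracketed part to $K\setminus\{i\}$, and assign $F_Kh_tZ_t$ to $K\setminus\{j_t\}$. Do this for every $K$ of size $s$. For $|K'|=s-1$, let $F_{K'}$ be the sum of the terms assigned to $K'$. Both properties are preserved, with
$$w_{s-1}\le w_s+O(\ell)+16n\ell/s.$$
Summing over $s$ gives $w_1=O(n\ell^2)$.

Finally,
$$p^{2(n-1)}f=\sum_{j=1}^nF_{\{j\}}\,(1-W_j).$$
If nobody wins, both sides equal $p^{2(n-1)}$. If $j$ wins, then $1-W_j=0$ and $F_{\{i\}}=0$ for all $i\ne j$, so both sides vanish. The right side lies in $\mathcal J(O(n\ell^2))$. ∎

### 3.3 The function lies outside the lattice

**Proposition 7.** *The function $f$ has an $n^2$-obstruction over $\mathbb F_p$.*

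*Proof.* Let $\mu$ be the product of the following weightings: $\nu$ on each gadget, $\omega$ on each block of each array, and the unit mass at zero on each sheet. Then $\langle\mu,1\rangle\ne0$. On the support of $\mu$ every block is nonzero, so every candidate violates (W1), and $f=1$.

Let $C$ be a conjunction of width less than $n^2$ with $\langle\mu,C\rangle\neq0$. We must show that $C$ is not a 1-certificate.

The number $\langle\mu,C\rangle$ is a product with one factor for each gadget, block and sheet, so all these factors are nonzero. Also, some candidate $j$ owns fewer than $n$ of the variables in $C$. Take an input in the support of $\mu$ that satisfies $C$. We change only variables of $j$, keeping $C$ satisfied, so that $j$ wins.

Fix a scale $k$. Since $C$ mentions fewer than $n$ bits of $z_{j,k}$, some block $t$ of this array contains a free variable. The factor of this block is nonzero, so by (2) the all-zero block is consistent with $C$. Set this block to zero. Since $n<p$, Lemma 3(b) lets us replace $g_{j,k}$ by a $t$-pure gadget consistent with $C$. After doing this at every scale, (W1) holds for $j$.

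The blocks of the other candidates are unchanged, so each contains a one. Since $C$ fixes fewer than $n\le L$ bits of $\sigma_j$, Lemma 5 gives a sheet consistent with $C$ that names a one in each required block. Then (W2) holds too.

The resulting input satisfies $C$ and has $f=0$. ∎

Propositions 6 and 7 prove Theorem 2.

## 4. From obstructions to matrices

We now transfer the lower bound to matrices. This does not require a general lifting theorem for $\mathrm{UC}_1$, because the obstruction itself can be lifted. In this section $f$ is an arbitrary Boolean function on $N$ variables.

Put $m=N^6$. A *row* is a vector $x\in[m]^N$, and a *column* is a table $y\in\{0,1\}^{N\times m}$. For $I\subseteq[N]$ and $\alpha\in[m]^I$, write
$$y[\alpha]=(y_{i,\alpha_i})_{i\in I}\in\{0,1\}^I.$$
For $\beta\in\{0,1\}^I$, define the rectangle
$$R_{I,\alpha,\beta}=\{x:x_I=\alpha\}\times\{y:y[\alpha]=\beta\}.$$
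The number of triples $(I,\alpha,\beta)$ with $|I|\le w$ is at most
$$\sum_{0\le i\le w}(2Nm)^i\le2N^{8w}. \tag{5}$$

**Theorem 8.** *Let $N$ exceed a suitable absolute constant, and let $1\le D\le N$ be an integer. Suppose $f:\{0,1\}^N\to\{0,1\}$ has a $D$-obstruction $\mu$ over a field $\mathbb F$. Then there is a set $Y$ of $m^N$ columns such that, for the square matrix*
$$M=\big(f(y[x])\big)_{x\in[m]^N,\;y\in Y},$$
*some matrix $A$ over $\mathbb F$ of the same shape has these properties:*

1. *$A$ is nonsingular and vanishes wherever $M$ does;*
2. *$\operatorname{rank}A[R]\le7N^{-D}m^N$ for every all-ones rectangle $R$ of $M$.*

Here $A[R]$ is the submatrix of $A$ on $R$. The proof uses the following result.

**Janson's inequality [Jan].** Let $S_1,\dots,S_Q$ be nonempty subsets, not necessarily distinct, of a finite family of independent random bits. Let $B_i$ be the event that all bits in $S_i$ equal one. Put
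$$\lambda=\sum_i\Pr[B_i],\qquad\Delta=\sum_{(i,j):\,S_i\cap S_j\ne\emptyset}\Pr[B_i\cap B_j],$$
where the second sum is over ordered pairs and includes $i=j$. Then the probability that no $B_i$ occurs is at most $\exp(-\lambda^2/(2\Delta))$.

### Step 1: spread sets contain robust lists

Put
$$\kappa=N^4,\qquad Q=2^N\kappa,\qquad\varepsilon=2^N\exp(-N^3/10).$$

A *list* consists of a nonempty set $J\subseteq[N]$ and a sequence $x^1,\dots,x^Q\in[m]^J$. A column $y$ is *bad* for the list if some string in $\{0,1\}^J$ is missing from $y[x^1],\dots,y[x^Q]$. The list is *robust* if a uniformly random column is bad for it with probability at most $\varepsilon$.

A nonempty set $X\subseteq[m]^J$ is *spread* if, for all $S\subseteq J$ and $\gamma\in[m]^S$, at most a $\kappa^{-|S|}$ fraction of its elements satisfy $x_S=\gamma$.

**Claim.** *If $J\neq\emptyset$ and $X\subseteq[m]^J$ is spread, then some robust list has all its entries in $X$.*

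*Proof.* Sample $x^1,\dots,x^Q$ independently and uniformly from $X$. Let $a_{ij}$ be the number of coordinates on which $x^i$ and $x^j$ agree, and put
$$\rho=Q^{-2}\sum_{(i,j):\,a_{ij}\ge1}2^{a_{ij}}.$$
The diagonal terms contribute at most $2^N/Q=1/\kappa$. For $i\ne j$, we have
$$2^{a_{ij}}\mathbf 1[a_{ij}\ge1]\le2(2^{a_{ij}}-1)=2\sum_{\emptyset\ne S\subseteq J}\mathbf 1[x^i_S=x^j_S].$$
As $X$ is spread, the right side has expectation at most $2((1+1/\kappa)^N-1)\le4N/\kappa$. So we can fix a sample with $\rho\le5N/\kappa=5/N^3$.

Now fix $z\in\{0,1\}^J$ and let $y$ be uniformly random. Apply Janson's inequality to the events $y[x^i]=z$, using the independent bits $\mathbf 1[y_{u,v}=z_u]$ for $u\in J$ and $v\in[m]$. Here $\lambda=Q2^{-|J|}$ and $\Delta=\rho\lambda^2$. So $z$ is missing with probability at most $\exp(-N^3/10)$. A union bound over $z$ proves the claim. ∎

### Step 2: choosing the columns

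Let $P$ be the multilinear polynomial over $\mathbb F$ with
$$P(z)=(-1)^{|z|}\mu(z)\qquad(z\in\{0,1\}^N).$$
Define $A(x,y)=P(y[x])$. This vanishes whenever $f(y[x])=0$.

By Möbius inversion, the coefficient of $z_1\cdots z_N$ in $P$ is $(-1)^N\langle\mu,1\rangle\neq0$. Hence the $m^N$ polynomials $y\mapsto P(y[x])$ are linearly independent: each has exactly one monomial of degree $N$, and these monomials are distinct.

A nonzero multilinear polynomial of degree at most $N$ is nonzero on at least a $2^{-N}$ fraction of the Boolean cube. To see this, choose a monomial of top degree and note that it survives every assignment to the other variables.

Draw columns independently and uniformly at random. If the vectors $A(\cdot,y)$ drawn so far do not span $\mathbb F^{m^N}$, some nontrivial combination of the rows vanishes on all of them. This combination is a nonzero multilinear polynomial of degree at most $N$, so the next draw increases the rank with probability at least $2^{-N}$. The expected number of draws needed for full rank is therefore at most $2^Nm^N$. By Markov's inequality,
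$$T=2^{N+2}m^N$$
draws give full rank with probability at least $3/4$.

There are at most $2^Nm^{NQ}$ lists. The probability that some robust list has $Q$ or more bad columns among the $T$ draws is thus at most
$$2^Nm^{NQ}(T\varepsilon)^Q=2^N\Big(2^{2N+2}N^{12N}\exp(-N^3/10)\Big)^Q<\tfrac14$$
for large $N$.

Fix an outcome with full rank and no such list, and let $Y$ consist of $m^N$ drawn columns that form a basis. From now on, $A$ and all rectangles are restricted to the columns in $Y$. Property 1 holds, and
$$\text{every robust list has fewer than $Q$ bad columns in }Y. \tag{6}$$

### Step 3: certificates give submatrices of low rank

Suppose the conjunction "$z_I=\beta$" is a 1-certificate of $f$. Put $J=[N]\setminus I$, and let $P_\beta$ be obtained from $P$ by substituting $z_I=\beta$.

For $S\subseteq J$, Möbius inversion shows that the coefficient of $\prod_{i\in S}z_i$ in $P_\beta$ is
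$$\sum_{U\subseteq S}(-1)^{|S|-|U|}P(\beta,\mathbf 1_U)=(-1)^{|S|+|\beta|}\langle\mu,C_S\rangle,$$
where $C_S$ is the conjunction "$z_I=\beta$ and $z_{J\setminus S}=0$". This is a 1-certificate of width $N-|S|$. So the coefficient vanishes when $|S|>N-D$.

It follows that every row of $A[R_{I,\alpha,\beta}]$ is a linear combination of the functions $y\mapsto\prod_{i\in S}y_{i,\gamma_i}$ with $|S|\le N-D$ and $\gamma\in[m]^S$. Counting these functions gives
$$\operatorname{rank}A[R_{I,\alpha,\beta}]\le\sum_{j=D}^N\binom Njm^{N-j}\le2N^{-5D}m^N. \tag{7}$$

### Step 4: arbitrary all-ones rectangles

Let $R=X_0\times Y_0$ be an all-ones rectangle of $M$. Start with $X=X_0$, and repeat the following while $|X|>N^{-D}m^N$. Choose an inclusion-maximal set $I\subseteq[N]$ for which some $\alpha\in[m]^I$ satisfies
$$|X'|\ge\kappa^{-|I|}|X|,\qquad\text{where }X'=\{x\in X:x_I=\alpha\}.$$
Such a set exists because $I=\emptyset$ satisfies the inequality. Call $X'$ a *piece*, and remove it from $X$. No pair $(I,\alpha)$ is used twice, since all remaining rows with $x_I=\alpha$ are removed together.

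Each piece satisfies
$$m^{N-|I|}\ge|X'|>\kappa^{-|I|}N^{-D}m^N.$$
Since $m/\kappa=N^2$, this gives $|I|<D/2$. In particular, $J=[N]\setminus I$ is nonempty. By maximality of $I$, the projection of $X'$ to $J$ is spread. By Step 1, we can choose a robust list from this projection.

Suppose $y\in Y_0$ is not bad for this list, and put $\beta=y[\alpha]$. As $x$ ranges over $X'$, the string $y[x]$ ranges over the whole subcube $z_I=\beta$. Since $R$ is all ones, "$z_I=\beta$" is a 1-certificate. So $X'\times Y_0$ is covered by the bad columns together with rectangles $R_{I,\alpha,\beta}$ to which (7) applies.

By (6), the number of bad columns for one piece is less than
$$Q\le N^N\le N^{-5D}m^N,$$
where we used $D\le N$. By (5), there are at most $2N^{4D}$ pieces, and at most $2N^{4D}$ rectangles $R_{I,\alpha,\beta}$ are used in all. We add the contributions of the leftover rows, the bad columns and these rectangles:
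$$\operatorname{rank}A[R]\le N^{-D}m^N+2N^{4D}\cdot N^{-5D}m^N+2N^{4D}\cdot2N^{-5D}m^N=7N^{-D}m^N.$$
This proves Theorem 8. ∎

## 5. Proof of Theorem 1

Take the function $f$ of Section 3, on $N=\Theta(n^2\log^2n)$ variables. By Proposition 7, Theorem 8 applies with $D=n^2$ and $\mathbb F=\mathbb F_p$. Let $M$ and $A$ be the resulting matrices, and put $e=2(n-1)$.

**Upper bounds.** By Proposition 6 and (3), both $p^ef$ and $1-f$ lie in $\mathcal J(d)$ for some $d=O(n\log^2n)$. Substituting $z=y[x]$ turns the conjunction "$z_I=\beta$" into
$$\sum_{\alpha\in[m]^I}\mathbf 1_{R_{I,\alpha,\beta}}.$$
So $p^eM$ and the complement of $M$ are nonnegative integer combinations of the matrices $\mathbf 1_{R_{I,\alpha,\beta}}$ with $|I|\le d$. By (5), each has nonnegative integer rank at most
$$2N^{8d}\le2^{C_0n\log^3n}$$
for an absolute constant $C_0$. Dividing by $p^e$ gives the same bound for $\operatorname{rank}_+(M)$.

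**Lower bound.** Suppose $p\nmid\tau$ and
$$\tau M^{\otimes s}=\sum_{j=1}^qu_jv_j^\top$$
with nonzero nonnegative integer vectors $u_j,v_j$. Reduce modulo $p$ and multiply entrywise by $A^{\otimes s}$. Since $A$ vanishes wherever $M$ does, we get
$$\tau A^{\otimes s}=\sum_{j=1}^q\operatorname{diag}(u_j)\,A^{\otimes s}\operatorname{diag}(v_j). \tag{8}$$
The left side has rank $m^{Ns}$.

By nonnegativity, the support of the integer matrix $u_jv_j^\top$ is an all-ones rectangle of $M^{\otimes s}$. Its coordinate projections $R_1,\dots,R_s$ are all-ones rectangles of $M$, and it is contained in their product. So the $j$-th summand of (8) has rank at most
$$\operatorname{rank}\big(A[R_1]\otimes\cdots\otimes A[R_s]\big)\le(7N^{-D}m^N)^s.$$
Therefore
$$q\ge(N^{n^2}/7)^s\ge2^{s\,n^2\log n}.$$

**Parameters.** Given a large $r$, let $n$ be the largest power of two with $C_0n\log^3n\le\log r$. Then $n=\Theta(\log r/(\log\log r)^3)$, and hence
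$$n^2\log n=\Theta\!\left(\frac{\log^2r}{(\log\log r)^5}\right).$$
This proves both parts of Theorem 1. ∎

## 6. What remains open

Let $b(r)$ be the largest binary rank of a 0/1 matrix with nonnegative rank at most $r$. Theorem 1 and (1) give
$$\Omega\!\left(\frac{\log^2r}{(\log\log r)^5}\right)\le\log b(r)\le O(\log^2r).$$
So the exponent in Watson's question is 2. I do not know whether the factor $(\log\log r)^5$ can be removed, as Pabbaraju [Pab] did for the analogous factor in the Alon–Saks–Seymour problem. The matrices here are also not explicit, since Lemmas 4 and 5 and the choice of $Y$ use the probabilistic method.
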